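\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cyl}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Control regions and scars for polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hassell, Hillairet and Marzuola proved that the eigenfunctions of a polygon keep a fixed share of their mass in any neighbourhood of the vertices. We show that in a rational polygon every open set that meets all singular periodic orbits has this property, and even observes the Schr\"odinger equation in arbitrarily short time. A version holds for all polygons. The condition is close to necessary. On almost every translation surface of genus at least two, every cylinder carries a sequence of exact eigenfunctions. On a generic surface of genus at least three, there are eigenfunctions that concentrate on a single closed saddle connection.
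\end{abstract}

\maketitle

\section{Introduction}

Throughout, $B$ is a polygon in the plane, with holes and slits allowed, and $\Delta_B\ge0$ is its Dirichlet or Neumann Laplacian. An open set $U$ is a \emph{control region} if $\int_U|u|^2\ge c(U)>0$ for all normalized eigenfunctions $u$. By the theorem of Hassell, Hillairet and Marzuola \cite{HHM}, neighbourhoods of the set of vertices are control regions. We show that it is enough to observe the periodic orbits through the vertices.

An orbit that hits a vertex has two natural continuations, the limits of the parallel orbits passing on its left and on its right. A \emph{singular periodic orbit} is a periodic orbit that hits a vertex and takes one of these continuations at every such hit. The polygon is \emph{rational} if the linear parts of the reflections in its sides generate a finite group.

\begin{thm}\label{poly}
Let $U$ be a relatively open subset of $\overline B$ that meets every singular periodic orbit. If $B$ is not rational, assume also that every complete orbit avoiding the vertices and $U$ is periodic. Then for every $T>0$ there is $C$ such that
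\[
\|u\|_{L^2(B)}^2\le C\int_0^T\|e^{-it\Delta_B}u\|_{L^2(U)}^2\,dt,\qquad u\in L^2(B).
\]
In particular, $U$ is a control region.
\end{thm}

As in \cite{HHM}, the natural setting is a compact, connected, orientable Euclidean surface with conical singularities (ESCS). Closed singular geodesics are the analogue there of singular periodic orbits; see Section~\ref{two}.

\begin{defn}
An open subset $U$ of an ESCS satisfies condition $(SC)$ if
\begin{enumerate}
\item every complete non-singular geodesic that avoids $U$ is periodic;
\item $U$ meets every closed singular geodesic.
\end{enumerate}
\end{defn}

Our main theorem is the following.

\begin{thm}\label{main}
Let $X$ be an ESCS and let $U$ satisfy $(SC)$. For every $T>0$ there is $C$ such that
\begin{equation}\label{obs}
\|u\|_{L^2(X)}^2\le C\int_0^T\|e^{-it\Delta}u\|_{L^2(U)}^2\,dt,\qquad u\in L^2(X).
\end{equation}
On a translation surface, part (1) of $(SC)$ follows from part (2).
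\end{thm}

The cylinder condition $(CC)$ of \cite{HHM} implies $(SC)$, and so holding a neighbourhood of the conical points is sufficient \cite[\S4]{HHM}. Under $(SC)$, however, the set $U$ may stay away from all the conical points, and the number of cylinders that it fails to control geometrically need not be finite.

One might hope that every nonempty open set is a control region, as on a torus. This is false.

\begin{thm}\label{Lshape}
Fix $0<c<a$ with $a/c\notin\Z$. Let $B$ be the union of $[0,a]\times[0,b]$ and $A=[0,c]\times[b,b+H]$. For almost every $(b,H)$ and every $j\ge1$, there are integers $m_n\to\infty$ and Dirichlet eigenfunctions $u_n$ of $B$ with
\[
\Big\|u_n-\1_A\sin\frac{m_n\pi x}{c}\,\sin\frac{j\pi(y-b)}{H}\Big\|_{L^2(B)}\to0 .
\]
\end{thm}

On translation surfaces much more is true. Below, strata have no marked points, ``almost every'' refers to Lebesgue measure in period coordinates, and ``generic'' refers to a residual set.

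\begin{thm}\label{super}
In each stratum of genus $g\ge2$, the following holds for almost every surface and for a generic surface. For every maximal cylinder $\cyl\cong(\R/L\Z)\times(0,H)$ and every $j\ge1$, there are eigenfunctions $u_n$, frequencies $k_n\to\infty$ in $(2\pi/L)\Z$ and phases $\theta_n$ with
\[
\big\|u_n-\1_\cyl\cos(k_nx+\theta_n)\sin(j\pi y/H)\big\|_{L^2}\to0 .
\]
\end{thm}

So the closure of a control region has to meet every closed cylinder. That is still not enough, because eigenfunctions can collapse onto the boundary of a cylinder. On a generic surface with simple zeros, a closed saddle connection $\gamma$ has a cylinder on one side. On its other side lies a component $M_\gamma$ of the complement of the cylinders parallel to $\gamma$. We call $\gamma$ \emph{toral} if $M_\gamma$ has genus one.

\begin{thm}\label{scar}
On a generic translation surface of genus $g\ge3$ with simple zeros, every non-toral closed saddle connection $\gamma$ carries a sequence of normalized eigenfunctions $u_n$ such that $|u_n|^2\,dx\,dy$ converges weakly to normalized arclength on $\gamma$.
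\end{thm}

\begin{cor}\label{both}
Let $X$ be a generic translation surface with simple zeros and let $U\subset X$ be open. If $U$ meets every closed saddle connection, then $U$ is a control region. If $U$ is a control region, then $\overline U$ meets every non-toral closed saddle connection and the closure of every maximal cylinder.
\end{cor}

\begin{rem}
The corollary falls short of an equivalence in two ways. There is the usual difference between $U$ and $\overline U$. Also, we do not know whether toral saddle connections carry scars, and in genus two all closed saddle connections are toral. Nor do we know whether the extra hypothesis in Theorem~\ref{poly} can be dropped for irrational polygons.
\end{rem}

\begin{rem}
The theorem of \cite{HHM} builds on Burq--Zworski \cite{BZ1,BZ2} and Marzuola \cite{M}. It was extended to convex polyhedra by Ceki\'c--Georgiev--Mukherjee \cite{CGM}. For convex polyhedra, Qu--Duan \cite{QD} obtained Schr\"odinger observability in sufficiently large time. In these three results on polygons and polyhedra the singular set lies in $U$, so diffraction plays no role.

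The eigenfunctions in Theorems~\ref{Lshape} and~\ref{super} are the superscars predicted by Bogomolny--Schmit \cite{BS}. Related quasimodes were studied in \cite{FU}. By Marklof--Rudnick \cite{MR}, such sequences have density zero. The idea of varying a parameter to reach exact eigenfunctions is due to Hassell \cite{H}. The closest work to Section~\ref{five} is that of Li--Zworski \cite{LZ}. They use the same stretching to find eigenfunctions concentrating in the rectangle of almost every stadium with elliptical wings, without asserting that individual eigenfunctions approach the model modes. Here an averaged eigenvalue count of Wegner type gives convergence in norm.
\end{rem}

The paper is organized as follows. Section~\ref{two} describes how semiclassical measures pass through conical points. Section~\ref{three} proves \eqref{obs}, and Section~\ref{four} treats translation surfaces and polygons. Section~\ref{five} gives a general construction of localized eigenfunctions, which is applied in Section~\ref{six}.

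\section{Semiclassical measures near conical points}\label{two}

Let $X$ be an ESCS and $P$ a finite nonempty set containing its conical points. We allow the angle $2\pi$ at points of $P$. Put $X_0=X\setminus P$, and let $\Delta\ge0$ be the Friedrichs Laplacian. The rays at a point $p$ of angle $\alpha$ are indexed by $Y_p=\R/\alpha\Z$.

A \emph{saddle connection} is a geodesic segment that meets $P$ exactly at its endpoints. There are countably many, and their lengths are bounded below. An oriented saddle connection $\sigma'$ is a \emph{successor} of $\sigma$ if it starts where $\sigma$ ends and the two rays there differ by $\pm\pi$. A \emph{closed singular geodesic} is a finite cyclic sequence of successors.

Each non-singular periodic geodesic lies in an isometrically immersed cylinder \cite[\S2]{HHM}. We extend it to a \emph{maximal cylinder} $(\R/L\Z)\times(0,H)\to X_0$. Here $H<\infty$, since all points are at bounded distance from $P$. Each boundary curve meets $P$ and has angle $\pi$ on the side of the cylinder, so it is a closed singular geodesic. In particular there are countably many maximal cylinders.

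By a \emph{quasimode} we mean a sequence $u=u_n$ in the domain of $\Delta$ with
\[
\|u\|=1,\qquad(\Delta-\lambda^2)u=f,\qquad\|f\|=O(1),\qquad\lambda=h^{-1}\to\infty .
\]
Along a subsequence it has a semiclassical measure $\mu$ on $S^*X_0$, which is invariant under the geodesic flow as long as the flow is defined \cite[Ch.~5]{Z}. We use polar coordinates $(r,\theta)$ on conical discs of radius $3r_0$ about the points of $P$.

\begin{lem}\label{tip}
For a quasimode and $\delta<r_0$ we have $\int_{r<\delta}|u|^2\le C/\log(r_0/\delta)+O(h)$, with $C$ absolute. Hence $\mu$ is a probability measure.
\end{lem}

\begin{proof}
Let $e(r)=r^2\int(|u_r|^2-r^{-2}|u_\theta|^2+\lambda^2|u|^2)\,d\theta$. The equation gives Rellich's identity
\begin{equation}\label{rellich}
e'(r)=2\lambda^2r\int|u|^2\,d\theta-2r^2\operatorname{Re}\int f\,\overline{u_r}\,d\theta .
\end{equation}
Since $u\in H^1$, we have $\int_0^{r_0}|e|\,dr/r\le C\lambda^2$, and in particular $e(0+)=0$. The mass in the disc of radius $r$ is therefore $\frac12h^2e(r)+O(h)$. This mass increases with $r$. Integrate it against $dr/r$ over $(\delta,r_0)$.
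\end{proof}

Let $m^-(\theta)$ and $m^+(\theta)$ be the $\mu$-mass per unit length of the ray $\theta\in Y_p$, oriented towards $p$ and away from $p$ respectively. The next lemma is a measure-theoretic form of the principle that diffracted waves are weaker than geometric ones \cite{CT,MW}.

\begin{lem}\label{hall}
For each finite set $A\subset Y_p$, we have $m^-(A)\le m^+\big((A+\pi)\cup(A-\pi)\big)$.
\end{lem}

\begin{proof}
Write $r^{1/2}u=\sum v_\nu(r)e^{i\nu\theta}$ and $r^{1/2}f=\sum g_\nu(r)e^{i\nu\theta}$. Put $b=h\nu$ and $j_\nu=(\lambda r)^{1/2}J_{|\nu|}(\lambda r)$. For $r\in[r_0,2r_0]$ and $|b|\le r_0/2$, Debye's expansion \cite[Ch.~10]{O} gives, uniformly,
\[
\sqrt{\pi/2}\;j_\nu=\rho^{-1/2}\cos\Phi+O(h),\qquad\sqrt{\pi/2}\;hj_\nu'=-\rho^{1/2}\sin\Phi+O(h),
\]
where
\[
\rho=\sqrt{1-b^2/r^2},\qquad\Phi=\lambda G-\tfrac\pi2|\nu|-\tfrac\pi4,\qquad G=\sqrt{r^2-b^2}+b\arcsin(b/r).
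\]
Applying \eqref{rellich} to $J_{|\nu|}(\lambda r)e^{i\nu\theta}$ shows that $j_\nu$ is bounded in $L^2(0,2r_0)$. Both this function and $u$ lie in the Friedrichs domain near $p$. Hence $v_\nu'j_\nu-v_\nu j_\nu'=-\int_0^rg_\nu j_\nu$, and so
\begin{equation}\label{wr}
hv_\nu'\cos\Phi+\rho v_\nu\sin\Phi=O(h)\big(\|g_\nu\|+|v_\nu|+|hv_\nu'|\big).
\end{equation}

Take $\psi\in C_c^\infty((-2,2);[0,1])$ with $\psi(0)=1$, and a small $\eps>0$. Define
\[
w^\pm=\psi(hD_\theta/\eps)\big(\rho(r,hD_\theta)\pm hD_r\big)r^{1/2}u .
\]
In $L^2([r_0,2r_0]\times Y_p,dr\,d\theta)$ these are bounded independently of $\eps$, and \eqref{wr} says that
\[
w^-=i\,e^{-2i\lambda G(r,hD_\theta)}e^{i\pi|D_\theta|}w^++o(1).
\]

Let $A_\eps$ be the $\eps$-neighbourhood of $A$, and let $N$ be a closed neighbourhood of $(A+\pi)\cup(A-\pi)$. For $|b|\le3\eps$ we have $\partial_bG=\arcsin(b/r)=O(\eps)$. By non-stationary phase, the first multiplier, cut off to such $b$, moves supports in $\theta$ by $O(\eps)$ up to an error $O(h^\infty)$. The second multiplier is $e^{i\pi D_\theta}$ on nonnegative frequencies and $e^{-i\pi D_\theta}$ on negative ones. Its kernel is thus smooth away from $\theta-\theta'=\pm\pi$, and $\1_{A_{C\eps}}e^{i\pi|D_\theta|}\1_{Y_p\setminus N}$ has norm $O_N(\eps^{1/2})$. It follows that
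\[
\|\1_{A_\eps}w^-\|\le\|\1_Nw^+\|+O_N(\eps^{1/2})+o(1).
\]

The measures $|w^\pm|^2\,dr\,d\theta$ converge to the projections of $\psi(b/\eps)^2(\rho\pm\xi_r)^2\mu$, where $b$ is now the angular momentum and $|\xi_r|=\rho$. The weight vanishes on incoming vectors for $w^+$ and on outgoing vectors for $w^-$. It equals $4$ on the remaining radial vectors. Let $n\to\infty$, then $\eps\to0$, and finally shrink $N$.
\end{proof}

\begin{prop}\label{carried}
Suppose that $U$ satisfies $(SC)$ and that $\|u_n\|_{L^2(U)}\to0$ for a quasimode $u_n$. Then $\mu$ is carried by non-singular periodic geodesics.
\end{prop}

\begin{proof}
The support of $\mu$ is invariant and does not meet the fibres over $U$. By part (1) of $(SC)$, its complete geodesics are periodic.

Consider the vectors that have an infinite past and reach $P$ at a time in $(j,j+1]$. By invariance their measure does not depend on $j\ge0$, so it is zero. The same holds with time reversed.

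It remains to treat saddle connections. Let $m(\sigma)$ be the mass per unit length of an oriented saddle connection $\sigma$, so that $\sum m(\sigma)<\infty$. Suppose that $m(\sigma)>0$. Let $S$ consist of $\sigma$ and of everything reached from $\sigma$ by chains of successors of positive mass. Let $S'\subset S$ be the set of successors of positive mass of elements of $S$. Every outgoing ray of positive mass is a saddle connection, by the preceding paragraph. So Lemma~\ref{hall}, applied to finite subsets of $S$, gives $m(S)\le m(S')$. This forces $\sigma\in S'$. Thus $\sigma$ lies on a closed singular geodesic all of whose segments have positive mass. That geodesic avoids $U$, contrary to part (2) of $(SC)$.
\end{proof}

\section{Proof of the observability estimate}\label{three}

We use Holmgren's theorem in the following form. A solution of the Schr\"odinger equation on $(t_1,t_2)\times D$, with $D$ flat and connected, is zero if it vanishes on $(t_1,t_2)\times D'$ for some nonempty open $D'\subset D$. Fix a nonzero $\vartheta\in C_c^\infty(0,T)$.

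The following lemma replaces the one-dimensional estimate of \cite{BZ2}. It needs no boundary condition.

\begin{lem}\label{oned}
Let $I_0\subset I\Subset I'$ be bounded intervals of positive length, and let $\eps>0$. There are $R$ and $C_\eps$ with the following property. If $v\in L^2((0,T)\times I')$ solves $i\partial_tv=-\partial_y^2v$ and $W(\sigma)=\int e^{it\sigma}\vartheta v\,dt$, then for every measurable $\Sigma\supset[-R,R]$,
\[
\int_\Sigma\|W\|_{L^2(I)}^2\,d\sigma\le\eps\|v\|^2+C_\eps\int_\Sigma\|W\|_{L^2(I_0)}^2\,d\sigma .
\]
\end{lem}

\begin{proof}
We have $-W''-\sigma W=F$, with $\int\|F\|_{L^2(I')}^2\,d\sigma\le C\|v\|^2$. For $|\sigma|\ge1$,
\[
\|W\|_{L^2(I)}^2\le C\|W\|_{L^2(I_0)}^2+C|\sigma|^{-1}\big(\|F\|_{L^2(I')}^2+\|W\|_{L^2(I')}^2\big).
\]
For $\sigma>0$ this follows from variation of constants. For $\sigma<0$ it follows by multiplying the equation by $\overline W$ and a cutoff. This settles the range $|\sigma|\ge R$ when $R$ is large.

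The map $v\mapsto W|_{[-R,R]\times I}$ is compact on the space of solutions. Suppose the inequality failed for $\Sigma=[-R,R]$ and every $C_\eps$. A weak limit would give a nonzero solution with $W=0$ on $[-R,R]\times I_0$. Since $W$ is entire in $\sigma$, the function $\vartheta v$ would vanish over $I_0$. By Holmgren's theorem $\vartheta v=0$, whereas compactness gives $W\ne0$ on $[-R,R]\times I$.
\end{proof}

Suppose that \eqref{obs} fails. Then there are unit vectors $u_n$ for which its right side tends to zero. By Holmgren's theorem, $u_n\rightharpoonup0$. Set
\[
w_n(\tau)=\int e^{it\tau}\vartheta(t)e^{-it\Delta}u_n\,dt .
\]
By Plancherel's theorem, $\|w_n(\tau)\|^2d\tau$ has a fixed total mass, and we normalize it to a probability measure on $\R$. With respect to these measures,
\begin{equation}\label{prob}
\tau\to+\infty,\qquad\frac{\|w_n\|_{L^2(U)}}{\|w_n\|}\to0,\qquad\frac{\|(\Delta-\tau)w_n\|}{\|w_n\|}=O(1)\qquad\text{in probability}.
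\end{equation}
The first statement holds because $u_n\rightharpoonup0$ and $\Delta$ has compact resolvent. The last holds because $(\Delta-\tau)w_n$ is given by the same integral with $\vartheta$ replaced by $-i\vartheta'$.

Consider a maximal cylinder, with coordinates $(x,y)\in(\R/L\Z)\times(0,H)$, and pull all functions back to it. The open set $U$ meets its boundary. So there is a compact interval $I_0\subset(0,H)$ such that all the closed geodesics $y\in I_0$ meet $U$. By compactness there is $\delta\in(0,\frac12)$ such that every geodesic starting over $I_0$ with $|\xi_x^2-1|\le2\delta$ reaches $U$ before it reaches $P$. For $I\Subset(0,H)$ put
\[
Z_{\tau,I}(w)=\big\|\1_{\{|D_x^2-\tau|\le\delta\tau\}}w\big\|_{L^2((\R/L\Z)\times I)} .
\]
By invariance of $\mu$, we have $Z_{\lambda^2,I_0}(u)\to0$ for every quasimode whose mass in $U$ tends to zero. Together with \eqref{prob}, this shows that the bounded ratio $Z_{\tau,I_0}(w_n)/\|w_n\|$ tends to zero in probability. Hence $\int Z_{\tau,I_0}(w_n)^2d\tau\to0$.

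Now expand $e^{-it\Delta}u_n=\sum_ke^{ikx-ik^2t}v_{n,k}(t,y)$, where $k\in(2\pi/L)\Z$. Each $v_{n,k}$ solves the equation of Lemma~\ref{oned}, and
\[
\int Z_{\tau,I}(w_n)^2d\tau=L\sum_k\int_{\Sigma_k}\|W_{n,k}\|_{L^2(I)}^2\,d\sigma,\qquad\Sigma_k=\{|\sigma|\le\delta(\sigma+k^2)\}.
\]
For all but finitely many $k$, the set $\Sigma_k$ contains $[-R,R]$. The other terms involve only bounded $\tau$, so they tend to zero by \eqref{prob}. Summing Lemma~\ref{oned} over $k$, and letting $n\to\infty$ and then $\eps\to0$, we obtain
\[
\int Z_{\tau,I}(w_n)^2\,d\tau\to0\qquad\text{for every }I\Subset(0,H).
\]

There are countably many cylinders, and each is exhausted by countably many intervals $I$. By a diagonal argument we can choose $\tau_n\to\infty$ so that $w_n(\tau_n)/\|w_n(\tau_n)\|$ is a quasimode for which the mass in $U$ and all these seminorms tend to zero. Its semiclassical measure gives no mass to non-singular periodic geodesics. This contradicts Lemma~\ref{tip} and Proposition~\ref{carried}, and proves \eqref{obs}.

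\section{Condition $(SC)$ for translation surfaces and polygons}\label{four}

We need two known facts about a translation surface.

First, the complement of the horizontal saddle connections is a finite union of cylinders and \emph{minimal components}. In a minimal component every infinite horizontal ray is dense \cite{MT}.

Second, suppose that the area is $S$ and that the angles at the points of $P$ add up to $2\pi m$. Then there is a cylinder of circumference at most $2^{2^{4m}}\sqrt S$ and area at least $S/m$ \cite[Theorem~1.3]{V}. Its height is therefore bounded below in terms of $m$ and $S$.

\begin{prop}\label{minimal}
The closure of every minimal component $M$ contains a closed singular geodesic.
\end{prop}

\begin{proof}
The completion of $M$ has horizontal boundary, and its upper and lower parts have the same total length. Glue them together by a piecewise translation. This gives a closed translation surface, in which the old boundary becomes a finite union of horizontal seams.

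Apply the matrix $\operatorname{diag}(e^{-t},e^t)$. It preserves $m$ and $S$, while the total length of the seams tends to zero. For large $t$, this length is less than the height of the cylinder given by \cite{V}. Some closed geodesic of that cylinder then misses the seams.

We have found a non-singular closed geodesic in $M$, and it is not horizontal. Consider its maximal cylinder in $X$. By transversality, the closed geodesics of this cylinder that cross a horizontal saddle connection form an open and closed set, which is therefore empty. So the cylinder lies in $M$, and its boundary lies in $\overline M$.
\end{proof}

A complete non-periodic geodesic is dense in a minimal component for its direction. By the proposition, it meets every open set that satisfies part (2) of $(SC)$. This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $X$ be the translation surface obtained by unfolding $B$ if $B$ is rational, and the double of $B$ otherwise. Let $P$ be the preimage of the vertices. Closed singular geodesics project to singular periodic orbits, so the preimage of $U$ satisfies $(SC)$. Odd and even reflection intertwine the Dirichlet and Neumann Laplacians with $\Delta$. Now apply Theorem~\ref{main}.
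\end{proof}

\section{Eigenfunctions of stretched translation surfaces}\label{five}

Let $X$ be a translation surface with coordinate forms $dx,dy$, and let $k=k_n\to\infty$. Let $\beta$ and $\omega_n$ be smooth closed real $1$-forms that vanish on a fixed neighbourhood of $P$, with $\omega_n\to0$ in $C^\infty$. They will be zero except in the proof of Theorem~\ref{scar}.

The forms $dx_n=dx+\omega_n$ and $dy$ define a translation surface $X_n$ with the same horizontal leaves as $X$. Derivatives and norms of $n$-dependent functions are taken on $X_n$. Put
\[
Q_s=-\partial_x^2-s\,\partial_y^2-k^2,\qquad\fq(u,v)=\la\nabla u,\nabla v\ra-k^2\la u,v\ra .
\]
Then $Q_s+k^2$ is the Laplacian of the surface $X_{n,s}$ obtained from $X_n$ by multiplying vertical lengths by $s^{-1/2}$.

Let $S_n$ be a multivalued primitive of $k\,dx_n+\beta/(2k)$. Let $\Omega$ be a nonempty open set made up of horizontal cylinders, saddle connections and conical points. We make the following assumption.

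\begin{itemize}
\item[(H)] The function $e^{iS_n}$ has a single-valued branch on $\Omega$. Its monodromy converges to a nontrivial character $\chi$ of $H_1(X,\Z)$. Every continuous multivalued function on $X_0$ that has monodromy $\chi^{-1}$ and is constant along horizontal leaves vanishes outside $\Omega$.
\end{itemize}

Functions in $H^1(X)$ with $\partial_xf=0$ are continuous on $X_0$. Let $\cF$ be the space of those that vanish outside $\Omega$, and define
\[
\fm(f,v)=\la\partial_yf,\partial_yv\ra+\la\beta(\partial_x)f,v\ra,\qquad f,v\in\cF .
\]
This is the form of a Schr\"odinger operator on a finite metric graph whose edges are the cylinders of $\Omega$. We call it the \emph{model operator}. Suppose that $e_*$ is a simple eigenvalue of it, with real normalized eigenfunction $f_*$. Let $\Pi$ be the orthogonal projection onto the span of $\varphi=e^{iS_n}f_*$ and $\overline\varphi$. These two functions are asymptotically orthonormal.

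\begin{prop}\label{stretch}
Assume (H), and let $\eps>0$. For every sufficiently small $d>0$ there is an interval $I\ni e_*$ of length at most $2$ such that, for all large $n$,
\[
\big|\{s\in[1-d,1+d]:\ \|\1_I(Q_s)-\Pi\|\ge\eps\}\big|\le\eps d .
\]
\end{prop}

\begin{proof}
Let $J=[1-d,1+d]$ and $I=[e_*-Kd,e_*+Kd]$, where $K\ge1$ will be chosen later and $Kd\le1$. We fix an energy $e$ and regard $s$ as the spectral parameter. Put
\[
\cV=\cV_n(e)=\sum_{s\in J}\ker(Q_s-e),\qquad\lambda^2=k^2+e .
\]
All estimates below are uniform for $e$ in bounded sets. Elements of different summands have orthogonal $y$-derivatives. So for each $\psi\in\cV$ there is $g\in L^2$ with
\begin{equation}\label{eqV}
\fq(\psi,v)-e\la\psi,v\ra=\la g,\partial_yv\ra\quad(v\in H^1),\qquad\|g\|\le d\,\|\partial_y\psi\| .
\end{equation}

\emph{Step 1: a Poincar\'e inequality.} We claim that for large $n$,
\begin{equation}\label{poinc}
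\|\psi\|\le C\|\partial_y\psi\|,\qquad\psi\in\cV .
\end{equation}
On an open coordinate rectangle, average $\psi$ in $y$ against a bump function. The average $a(x)$ differs from $\psi$ by $O(\|\partial_y\psi\|)$ in $L^2$. By \eqref{eqV}, it satisfies $a''+\lambda^2a=O(\|\partial_y\psi\|)$. So on the rectangle,
\[
\psi=a_+e^{i\lambda x}+a_-e^{-i\lambda x}+O(\|\partial_y\psi\|).
\]
On overlapping rectangles, the constants $a_\pm$ agree up to the same error. Follow a chain of rectangles around a loop on which $\chi\ne1$. This gives $a_\pm=O(\|\partial_y\psi\|)$. The bound then spreads to a finite family of rectangles covering $X$ up to a null set, which proves \eqref{poinc}.

The eigenvalues of $Q_s$ form analytic branches $e_j(s)$, with analytic orthonormal eigenfunctions $u_j(s)$. We have $e_j'=\|\partial_yu_j\|^2$, which is positive by \eqref{poinc}. At a crossing, the $\partial_yu_j$ are orthogonal. Let $s_i\in J$ be the parameters at which the branches take the value $e$, and let $\psi_i$ be the corresponding functions $u_j/\|\partial_yu_j\|$. They form a basis of $\cV$, and the $\partial_y\psi_i$ are orthonormal. We change variables from $s$ to $e$ on each branch. For any nonnegative quadratic form $N$ and bounded measurable set $E$, this gives
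\begin{equation}\label{coarea}
\int_J\sum_{e_j(s)\in E}N(u_j(s))\,ds=\int_E\sum_iN(\psi_i)\,de .
\end{equation}
For a linear functional $\ell$ we will also use
\begin{equation}\label{bessel}
\sum_i|\ell(\psi_i)|^2=\sup\{|\ell(\psi)|^2:\ \psi\in\cV,\ \|\partial_y\psi\|=1\}.
\end{equation}

\emph{Step 2: weak limits.} Let $\psi_n\in\cV_n(e_n)$, with $\|\partial_y\psi_n\|\le1$ and $e_n\to e$. By \eqref{poinc}, a subsequence of $e^{-iS_n}\psi_n$ converges weakly, locally on the universal cover of $X_0$. The limit has monodromy $\chi^{-1}$ and its $y$-derivative is in $L^2$.

Take $v=e^{iS_n}\rho$ in \eqref{eqV}, with $\rho$ smooth and supported in a chart. This gives $k\la e^{-iS_n}\psi_n,\partial_x\rho\ra=O(1)$. So the limit is constant along horizontal leaves. It is therefore continuous, and by (H) it vanishes outside $\Omega$. Using the single-valued branch on $\Omega$, we regard the limit as an element $f\in\cF$, of bounded norm.

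We have $(\partial_xS_n)^2-i\partial_x^2S_n=k^2+\beta(\partial_x)+o(1)$ and $\partial_yS_n=o(1)$. An integration by parts in $x$ then shows that
\begin{equation}\label{limit}
\fq(\psi_n,e^{iS_n}v)\to\fm(f,v),\qquad v\in\cF .
\end{equation}
By \eqref{eqV}, $|\fm(f,v)-e\la f,v\ra|\le d\|\partial_yv\|$. Since $e_*$ is simple, it follows that
\begin{equation}\label{near}
\|f-\la f,f_*\ra f_*\|\le CKd\qquad\text{if }e\in I .
\end{equation}

\emph{Step 3: the spectral mass of $\varphi$ lies in $I$.} Let $\ell(\psi)=\fq(\psi,\varphi)-e_*\la\psi,\varphi\ra$. By \eqref{limit} and \eqref{bessel}, $\sum_i|\ell(\psi_i)|^2\to0$. Also,
\[
(e-e_*)\la\psi_i,\varphi\ra=\ell(\psi_i)+(s_i-1)\la\partial_y\psi_i,\partial_y\varphi\ra .
\]
Hence $\sum_i|\la\psi_i,\varphi\ra|^2\le(Cd^2+o(1))/(e-e_*)^2$, where $C$ depends only on $f_*$. For each fixed $E_0$, formula \eqref{coarea} gives
\[
\int_J\|\1_{[-E_0,E_0]\setminus I}(Q_s)\varphi\|^2ds\le Cd/K+o(1).
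\]
We can approximate $f_*$ in $L^2$ by smooth $v\in\cF$ supported inside the cylinders, and for these $\|Q_se^{iS_n}v\|=O(1)$. So the spectral mass of $\varphi$ outside $[-E_0,E_0]$ is uniformly small when $E_0$ is large. The same statements hold for $\overline\varphi$. Thus
\begin{equation}\label{lower}
\limsup_n\frac1{|J|}\int_J\|(1-\1_I(Q_s))\Pi\|^2ds\le C/K .
\end{equation}

\emph{Step 4: nothing else lies in $I$.} Choose finitely many cutoffs $\rho$, each supported in a chart, with $\sum\rho^2=1$ outside the $\delta$-neighbourhood of $P$. Write $\zeta=(\xi,\eta)$ for the Fourier variable. For $R\ge1$ put
\[
D=\{|\eta|\le R,\ \big||\xi|-k\big|\le R\},\qquad D'=\{|\zeta|\le2k\}\setminus D,
\]
\[
N(u)=\sum_\rho\Big(\|\widehat{\rho u}\|_{L^2(D')}^2+\|\big(\rho(1-\Pi)u\big)^\wedge\|_{L^2(D)}^2\Big).
\]
Let $e\in I$. In the rest of this step, constants may depend on the cutoffs.

On $D$ we use \eqref{bessel}, Step 2 and \eqref{near}. Since $\cV$ is invariant under conjugation, they apply to both halves of $D$. They give $\sum_i|(\rho(1-\Pi)\psi_i)^\wedge|^2\le CK^2d^2+o(1)$ uniformly on $D$.

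On $D'$ we use the equation. By \eqref{poinc} and \eqref{bessel}, for any cutoff $\rho'$ the sequence $(\widehat{\rho'\psi_i}(\zeta))_i$ has $\ell^2$ norm at most $C\la\eta\ra^{-1}$. Moreover,
\[
(|\zeta|^2-\lambda^2)\widehat{\rho\psi_i}=(s_i-1)\big(\rho\,\partial_y^2\psi_i\big)^\wedge+\big([\Delta,\rho]\psi_i\big)^\wedge .
\]
The two terms on the right have $\ell^2$ norms at most $Cd\la\eta\ra$ and $C\la\zeta\ra\la\eta\ra^{-1}$. So for $|\zeta|\le2k$,
\[
\sum_i|\widehat{\rho\psi_i}(\zeta)|^2\le\frac C{\la\eta\ra^2}\min\Big(1,\frac{(d\la\eta\ra^2+k)^2}{(|\zeta|^2-\lambda^2)^2}\Big).
\]
We integrate this over three parts of $D'$.
\begin{itemize}
\item If $|\eta|\le R$, then $\big||\zeta|^2-\lambda^2\big|\ge\frac k2\big||\xi|-k\big|$ for large $n$. The contribution is $O(1/R)$.
\item If $R\le|\eta|\le k/2$, the integral in $\xi$ is $O(d/k+\eta^{-2})$. The contribution is $O(d+1/R)$.
\item If $|\eta|\ge k/2$, polar coordinates give the contribution $O(d+1/k)$.
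\end{itemize}
By \eqref{coarea}, we conclude that
\begin{equation}\label{upper}
\limsup_n\frac1{|J|}\int_J\sum_{e_j(s)\in I}N(u_j(s))\,ds\le C_\delta K\big(d+R^{-1}+R^2K^2d^2\big).
\end{equation}

Let $u$ be a unit vector in the range of $\1_I(Q_s)$. Then $N(u)$ is at most the sum in \eqref{upper}. Up to a constant factor, $\|(1-\Pi)u\|^2$ is bounded by $N(u)$ and three further terms.
\begin{itemize}
\item The mass of $u$ and $\Pi u$ within distance $\delta$ of $P$. This is $O(1/|\log\delta|)+o(1)$, by Lemma~\ref{tip} on $X_{n,s}$.
\item The mass of $\widehat{\rho u}$ in $|\zeta|>2k$. This is $o(1)$ by ellipticity.
\item The mass of $\widehat{\rho\Pi u}$ outside $D$. Its upper limit in $n$ tends to zero as $R\to\infty$.
\end{itemize}
Choose $K$ large and $\delta$ small, then $R$ large, and then $d$ small. By \eqref{lower} and \eqref{upper}, the average over $J$ of
\[
\|\1_I(Q_s)-\Pi\|^2\le2\|(1-\Pi)\1_I(Q_s)\|^2+2\|(1-\1_I(Q_s))\Pi\|^2
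\]
is as small as we please for large $n$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{cor}\label{ae}
Suppose in addition that $\beta=\omega_n=0$. Then for almost every $s>0$ there are intervals $I_n$ such that $\|\1_{I_n}(Q_s)-\Pi\|\to0$ along a subsequence.
\end{cor}

\begin{proof}
Let $G_\eps$ be the set of $s$ for which, for infinitely many $n$, some interval achieves distance less than $\eps$. Stretching $X$ changes neither the hypotheses nor $\Pi$. So the proposition applies at every $s_0>0$, and $G_\eps$ has lower density at least $\frac12$ at every point. By Lebesgue's density theorem it has full measure. Intersect over $\eps=1/m$.
\end{proof}

\section{Scars on cylinders and on saddle connections}\label{six}

\begin{proof}[Proof of Theorem~\ref{Lshape}]
The unfolding of $B$ consists of two horizontal cylinders. One has circumference $2a$. The other, which we take as $\Omega$, has circumference $2c$ and height $2H$. Since $a/c\notin\Z$, we can choose $k_n\in(\pi/c)\Z$ so that the monodromy of $e^{ik_nx}$ converges and $\lim e^{2iak_n}\ne1$. A function as in (H) then vanishes on the first cylinder and on its boundary, which contains all the horizontal saddle connections. So (H) holds.

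The model operator is the Dirichlet Laplacian on an interval of length $2H$. Take $f_*$ proportional to $\sin(j\pi(y-b)/H)$. Both projections in Corollary~\ref{ae} commute with the two reflections of the unfolding. The part of the range of $\Pi$ that is odd under both is spanned by $f_*\sin k_nx$. The corresponding part of the range of $\1_{I_n}(Q_s)$ is therefore spanned by a single Dirichlet eigenfunction, close to $f_*\sin k_nx$. This proves the theorem for almost every point on each ray in the $(b,H)$ plane. The good set is a $G_\delta$ set, because isolated spectral projections vary continuously, and Fubini's theorem applies.
\end{proof}

The following condition excludes countably many proper real-analytic subsets in period coordinates. It therefore holds on a residual set of full measure.

\begin{itemize}
\item[(Q)] Every nonzero $\gamma\in H_1(X,\Z)$ has nonzero period. After a rotation making this period horizontal, $\int dx$ is injective on $H_1(X,\Z)$, and $\int dy$ vanishes on $H_1(X,P;\Z)$ only on rational multiples of $\gamma$.
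\end{itemize}

Suppose that (Q) holds and that $\cyl$ is a horizontal cylinder with core $\gamma$. Non-separating simple closed curves are primitive in homology. So every horizontal saddle connection is a loop homologous to $\gamma$, every horizontal cylinder is homologous to $\gamma$, and each boundary component of such a cylinder is a single loop. No cone angle equals $2\pi$, so each of these loops borders a minimal component.

The heights of two horizontal cylinders have irrational ratio. Indeed, a rational relation would give a relative class with no vertical period that has nonzero intersection number with a core curve.

\begin{proof}[Proof of Theorem~\ref{super}]
Assume (Q), and let $\Omega$ be the union of the horizontal cylinders. In each minimal component choose a point $z$ with an infinite forward orbit. Let $c_m$ be loops that follow this orbit and close up along vertical segments of lengths tending to zero. Their vertical periods are nonzero, so $c_m\notin\Q\gamma$.

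The characters that are trivial on $\gamma$ form a connected torus. For a Haar-random element $\chi$ of this torus, each $\chi(c_m)$ is uniformly distributed on the circle. So we can fix $\chi$ such that $\chi(c_m)\not\to1$, for each of the finitely many components. A function as in (H) must then vanish at $z$. By minimality and continuity, it vanishes outside $\Omega$. By (Q) and Kronecker's theorem, there are $k_n\to\infty$ in $(2\pi/L)\Z$ such that the monodromy of $e^{ik_nx}$ tends to $\chi$. Thus (H) holds.

The model operator is a direct sum of Dirichlet Laplacians on intervals with irrational length ratios. So $e_*=(j\pi/H)^2$ is simple, and Corollary~\ref{ae} applies. The range of $\1_{I_n}(Q_s)$ contains a real eigenfunction. It is close to a real element of the range of $\Pi$, which has the form required in the theorem.

Finally, a cylinder persists on an open subset of the stratum, and countably many such open sets account for all pairs $(X,\cyl)$. In each of them, the surfaces having spectral projections as above form a $G_\delta$ set. Stretching perpendicular to $\cyl$ is a smooth flow, and we have shown that this set has full measure on each flow line through a surface satisfying (Q). By Fubini's theorem it has full measure. It is therefore dense, and hence residual.
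\end{proof}

From now on all zeros are simple, so that the cone angles are $4\pi$. A closed saddle connection $\gamma$ then has angle $\pi$ on one side, where it bounds a cylinder $\cyl$. We rotate so that $\gamma$ is horizontal with $\cyl$ above it, and let $p$ be the zero on $\gamma$.

Assume (Q). The cylinders homologous to $\cyl$ cut $X$ into minimal components, each with two boundary loops. No two of these loops share a zero, since otherwise there would be a cylinder in the class $2\gamma$. Let $M=M_\gamma$, and let $q'$ be the zero on its second boundary loop. By Gauss--Bonnet, $\overline M$ contains $2\operatorname{genus}(M)$ zeros. So if $\gamma$ is not toral, $M$ has two distinct interior zeros $q_1,q_2$.

This configuration persists on a neighbourhood $O$ of $X$, and no new cylinder homologous to $\cyl$ appears there. Indeed, the cores of such cylinders would converge to a closed horizontal path on $X$ of the same length as $\gamma$. That path is homotopic to one of the old cores, and homotopic cylinders coincide.

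\begin{proof}[Proof of Theorem~\ref{scar}]
Countably many sets $O$ cover all the pairs $(X,\gamma)$ in which $X$ satisfies (Q) and $\gamma$ is not toral. Fix one of them and a small $\eps>0$. Consider the surfaces in $O$ that have a nonzero spectral subspace, above the energy $1/\eps$, all of whose unit vectors have mass less than $\eps$ outside the $\eps$-neighbourhood of $\gamma$. They form an open set, and we show that it is dense. Baire's theorem then gives eigenfunctions concentrating on $\gamma$. By Lemma~\ref{tip} and invariance, their limit is normalized arclength.

The idea is to place two cylinders of very small area next to $\gamma$. They act as a potential well and bind a state that decays exponentially into $\cyl$. Fix a large number $\kappa$, depending only on $\eps$ and on a small ball in $O$ that we want to meet.

\emph{Step 1: two thin cylinders.} Start from a surface in the ball that satisfies (Q). The second outgoing horizontal ray at $p$ is dense in $M$. So it passes directly below $q_1$ and directly above $q_2$, at distances that are as small as we like.

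Perturb the vertical periods, keeping $\gamma$ horizontal, so that the absolute ones lie in $N^{-1}\Z$ for some $N$ and the zeros have distinct heights in $\R/N^{-1}\Z$. All horizontal leaves are now compact, and the singular leaf through each zero is a figure eight. At $p$ it consists of $\gamma$ and a second loop $\gamma_2$, of lengths $L$ and $\ell$. If the perturbation is small enough, $\gamma_2$ still passes just below $q_1$ and just above $q_2$. Three cylinders adjoin this leaf: $\cyl$ above $\gamma$, a cylinder $\cyl_2$ above $\gamma_2$, and a cylinder $\cyl_3$ below both loops. Call their heights $H,H_2,H_3$.

Now lower $q_1$, keeping the absolute periods and the other zeros fixed, and stop just before it first meets $\gamma_2$. Then raise $q_2$ in the same way. Both moves are small, they do not change $\ell$, and they make $H_2$ and $H_3$ arbitrarily small. We may thus assume that the heights of the zeros are again distinct, that
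\begin{equation}\label{thin}
\operatorname{area}(\cyl_2\cup\cyl_3)\le\kappa^{-2},
\end{equation}
and that $H_2,H_3$ are smaller than the distance in $\R/N^{-1}\Z$ between the heights of $p$ and $q'$. The far ends of $\cyl_2$ and $\cyl_3$ are then not at $q'$. Comparing circumferences shows that they are not at $p$. So they are at interior zeros of $M$. Call the resulting surface $X$.

\emph{Step 2: the model graph.} The loop $\gamma_2$ is not homologous to $\gamma$, since $\cyl_2\subset M$. Hence it does not separate $M$. Choose a character $\chi$ whose kernel is exactly $H_1(X,\Z)\cap(\Q\gamma+\Q\gamma_2)$. Call a horizontal cylinder \emph{resonant} if its core lies in this kernel. Call a zero resonant if its three adjoining cylinders are. Let $\Omega$ be the union of the resonant cylinders and the figure eights at resonant zeros.

For any $\beta$, take $k_n=n$. We can choose $\omega_n=O(1/n)$, in the span of a fixed basis of closed forms vanishing near $P$, so that $e^{iS_n}$ has monodromy exactly $\chi$. A function as in (H) vanishes on each non-resonant cylinder, and by continuity on the whole of each adjoining figure eight. So (H) holds.

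Let $r\ne p$ be a resonant zero. Remove small pairs of pants around the figure eights at $p$ and $r$. The three boundary curves at $r$ lie in different components. Otherwise some closed curve would cross one of them once while missing $\gamma$ and $\gamma_2$, contrary to resonance. None of these curves is null-homologous, so each of the three components also has exactly one boundary curve at $p$. Thus the cylinders at $r$ are homologous to $\cyl,\cyl_2,\cyl_3$.

In particular, no interior zero of $M$ is resonant. Let $q$ be the zero at the far end of $\cyl$. If $q$ is resonant, its other two cylinders $\cyl_2',\cyl_3'$ are homologous to $\cyl_2,\cyl_3$. They lie in $M$, because $\gamma_2$ does not separate $M$. In that case $q=q'$, and $\cyl_2',\cyl_3'$ end at interior zeros of $M$.

The component of the model graph that contains $p$ is therefore a tree. Its edges are $\cyl,\cyl_2,\cyl_3$, and possibly $\cyl_2',\cyl_3'$, of heights $H_2',H_3'$. There are Dirichlet conditions at its leaves. At an inner vertex the functions are continuous, and the outgoing derivatives, weighted by the circumferences, add up to zero. The potential on an edge is the period of $\beta$ over the core divided by the circumference.

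\emph{Step 3: a bound state.} Choose $\beta$ with $\int_\gamma\beta=\kappa^2L$ and $\int_{\gamma_2}\beta=-\eta^2\ell$, where $\eta$ is large. The potential equals $\kappa^2$ on $\cyl$, and $-\eta_j^2$ on $\cyl_j$ and $\cyl_j'$, where
\[
\eta_2=\eta,\qquad\eta_3=c\eta+o(1)\quad(\eta\to\infty),\qquad c=\sqrt{\ell/(L+\ell)} .
\]
After a slight change of heights, $H_2,cH_3,H_2',cH_3'$ are rationally independent. Fix $\tau>0$ small compared with the reciprocals of these heights. By Kronecker's theorem there are arbitrarily large $\eta_0$ such that, modulo $\pi$, the numbers $\eta_jH_j$ are arbitrarily close to $\pi/2$ and the numbers $\eta_jH_j'$ are arbitrarily close to $\pi/4$. For $|\eta-\eta_0|\le\tau$, all four stay within $\pi/8$ of these values.

For such $\eta$, solve the model equation at energy $0$ on the tree, with $f=1$ at $p$ and with all the vertex conditions except the derivative condition at $p$. On $\cyl_2$ and $\cyl_3$ the solution is a sine, bounded by $2$. At $q$ we get either a Dirichlet condition or, since $\cot\eta_jH_j'>0$, a condition $f'(H)=-\varrho f(H)$ with $\varrho>0$. So on $\cyl$,
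\begin{equation}\label{evan}
\frac{\sinh\kappa(H-y)}{\sinh\kappa H}\le f(y)\le\frac{\cosh\kappa(H-y)}{\cosh\kappa H},
\end{equation}
and $|f|\le Ce^{-\kappa H}$ on the $\cyl_j'$. The remaining condition at $p$ is
\[
Lf'(0)=\ell\,\eta_2\cot\eta_2H_2+(L+\ell)\,\eta_3\cot\eta_3H_3,
\]
where $f'(0)$ is the derivative on $\cyl$. By \eqref{evan}, the left side is bounded independently of $\eta$. The right side is large and positive at $\eta_0-\tau$, and large and negative at $\eta_0+\tau$. So the condition holds for some $\eta$, and $0$ is an eigenvalue of the tree.

This eigenvalue is simple on the tree. An eigenfunction is determined by its restriction to $\cyl$, and that restriction solves a Sturm--Liouville problem with separated boundary conditions. Scaling the heights in the other components of $\Omega$ moves their eigenvalues strictly. So after a further slight change, $e_*=0$ is a simple eigenvalue of the whole model operator.

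By \eqref{evan}, $\|f\|^2\ge(C\kappa)^{-1}$. By \eqref{thin} and \eqref{evan}, the mass of $f$ outside the $\eps/2$-neighbourhood of $\gamma$ is at most $C(\kappa^{-2}+e^{-\kappa\eps})$. These constants depend only on the ball in $O$. So for large $\kappa$, the normalized eigenfunction $f_*$ has as little mass as we like outside that neighbourhood. Proposition~\ref{stretch} now gives surfaces $X_{n,s}$, arbitrarily close to $X$, that have the required spectral subspace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{both}]
The segments of a closed singular geodesic are parallel. Under (Q), their classes are multiples of the class of the whole geodesic, so they are closed saddle connections. The first assertion therefore follows from Theorem~\ref{main}. The second follows from Theorems~\ref{super} and~\ref{scar}.
\end{proof}

\begin{rem}
On almost every surface with simple zeros, each zero lies on the boundary of a cylinder that is homologous to no other \cite{EMZ}. We saw that under (Q) this persists on a neighbourhood, so it also holds generically. For such a boundary loop, $M_\gamma$ has genus $g-1$. Thus for $g\ge3$, Theorem~\ref{scar} provides a scar through every zero. In particular, on a generic surface of genus at least three with simple zeros, the theorem of \cite{HHM} fails as soon as one conical point is left out.
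\end{rem}

\end{document}
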